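\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lemma}{Lemma}
{\theoremstyle{definition}\newtheorem{remark}[lemma]{Remark}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
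\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\Yreg}{Y_{\mathrm{reg}}}

\begin{document}

\begin{center}
{\LARGE\bf A factoriality criterion for twisted\\[0.5ex] Lie group von Neumann algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We compute the center of the twisted group von Neumann algebra $L_\om(G)$ for every second countable locally compact group $G$ whose identity component is a Lie group, and every Borel $2$-cocycle $\om$. For Lie groups with countably many components, we obtain an intrinsic criterion: $L_\om(G)$ is a factor if and only if the twisted coadjoint action on the admissible linear forms is ergodic and the component groups of its stabilizers satisfy an equivariant form of Kleppner's condition.
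\end{abstract}

\section{Introduction}

For a countable group $\Gamma$, factoriality is decided by conjugacy classes. The algebra $L(\Gamma)$ is a factor precisely when $\Gamma$ is icc \cite{MvN43}, and a twisted algebra $L_\om(\Gamma)$ is a factor precisely when $\Gamma$ has no nontrivial finite $\om$-regular conjugacy class \cite{Kle62}. Vaes showed in \cite{Vae24} that nondiscrete groups behave differently. Factoriality of $L(G)$ does not pass to $L_\om(G)$, already for $G=\R^2\rtimes\SL_2(\Z)$, and in his main example the twist even creates a diffuse center. He regards this as evidence against the existence of an intrinsic criterion for locally compact groups.

We prove that such a criterion does exist for all Lie groups, with an arbitrary countable group of components. It follows from a formula for the center of $L_\om(G)$ in the language of the orbit method, which we now set up. We write \emph{lcsc} for locally compact second countable, $H^\circ$ for the identity component of a group $H$, and $\pi_0(H)=H/H^\circ$.

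Let $G$ be a lcsc group such that $G^\circ$ is a Lie group. A Borel $2$-cocycle $\om\in Z^2(G,\T)$ defines a central extension $1\to\T\to E\to G\to 1$ of lcsc groups. Denote by $\fe$ the Lie algebra of $E$, and identify the Lie algebra $\ft$ of $\T$ with $\R$ through $s\mapsto e^{is}$. Then $G$ acts on the affine space
$$\fe_1^*=\{\xi\in\fe^*\mid \xi|_\ft=\mathrm{id}\}\;.$$
For trivial $\om$, this is the coadjoint action on $\fg^*$. The stabilizer $E_\xi$ of $\xi\in\fe_1^*$ acts on the symplectic space $W_\xi=\fe/\fe_\xi$, with form $\xi([\,\cdot\,,\cdot\,])$. Let $\Mp(W_\xi)\to\Sp(W_\xi)$ be the metaplectic double cover, with kernel $\{1,\eps\}$ (also when $W_\xi=0$), and put
\begin{equation}\label{eq.twist}
\widetilde E_\xi=\{(h,m)\in E_\xi\times\Mp(W_\xi)\mid h\text{ and }m\text{ have the same action on }W_\xi\}\,\big/\,\{(1,1),(-1,\eps)\}\;.
\end{equation}
Following Duflo \cite{Duf82a}, we call $\xi$ \emph{admissible} if $\widetilde E_\xi^\circ$ has a character $\chi_\xi$ with differential $i\xi|_{\fe_\xi}$. In that case,
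$$\Gamma_\xi=\widetilde E_\xi/\ker\chi_\xi$$
is a central extension of $\pi_0(G_\xi)$ by $\T$. We write $M(\Gamma_\xi)$ for the corresponding twisted group von Neumann algebra of $\pi_0(G_\xi)$. Each $g\in G$ induces isomorphisms $\Gamma_\xi\to\Gamma_{g\cdot\xi}$.

Let $X$ be the set of admissible $\xi$ such that every torus in $E_\xi$ is central in $E_\xi^\circ$. Here a torus is a compact connected abelian subgroup. For $\xi\in X$, denote by $S_\xi$ the largest torus of $E_\xi$. Given a torus $\T\subset S\subset E$ and a linear form $\ell$ on its Lie algebra $\fs$, consider the affine space
$$F(S,\ell)=\{\xi\in\fe^*\mid S\text{ fixes }\xi\text{ and }\xi|_\fs=\ell\}\;.$$
We say that a $G$-invariant Borel set $B\subset X$ is \emph{null} if, for all $(S,\ell)$, the set $\{\xi\in B\cap F(S,\ell)\mid S_\xi=S\}$ has Lebesgue measure zero in $F(S,\ell)$. Lebesgue measure on a point has mass one. When $G$ contains no circle, $X$ is simply $\fe_1^*$ with its usual null sets.

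\begin{letterthm}\label{thm.center}
Let $G$ be a lcsc group whose identity component is a Lie group, and let $\om$ be a Borel $2$-cocycle on $G$. The center of $L_\om(G)$ is canonically isomorphic with the algebra of bounded Borel sections
$$X\ni\xi\mapsto z_\xi\in M(\Gamma_\xi)\qquad\text{satisfying}\qquad z_{g\cdot\xi}=g\cdot z_\xi\quad\text{for all }g\in G,\ \xi\in X,$$
where sections that agree outside a null set are identified.
\end{letterthm}

For a Lie group, the groups $\pi_0(G_\xi)$ are countable and discrete, and we get the following criterion.

\begin{letterthm}\label{thm.factor}
Let $G$ be a Lie group with countably many components, and let $\om$ be a Borel $2$-cocycle on $G$. Then $L_\om(G)$ is a factor if and only if the following two conditions hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every $G$-invariant Borel subset of $X$ is null or has a null complement.
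\item If $(C_\xi)_{\xi\in X}$ is a $G$-equivariant Borel family of finite subsets $C_\xi\subset\Gamma_\xi\setminus\T$ on which the quotient map $\Gamma_\xi\to\pi_0(G_\xi)$ is injective, then $C_\xi=\emptyset$ outside a null set.
\end{enumerate}
\end{letterthm}

When $G$ is discrete, $X$ is a point and (ii) is Kleppner's condition. When almost all stabilizers are connected, (ii) is automatic and the center of $L_\om(G)$ is $L^\infty(X)^G$.

The theorem also explains why a twist can destroy factoriality: it replaces a linear action by an affine one, which may have different stabilizers. For $G=\R^2\rtimes\SL_2(\Z)$, the linear action on $X=\R^2$ is ergodic and almost every stabilizer equals $\R^2$. After twisting by the symplectic form of $\R^2$, the action is transitive with stabilizer $\SL_2(\Z)$, and (ii) fails because of the central element $-I_2$.

The assumption on $G^\circ$ in Theorem \ref{thm.center} is harmless. For an arbitrary lcsc group $G$, let $K$ be the largest compact normal subgroup of $G^\circ$. Mackey's theory \cite{Mac58} writes $L_\om(G)$ as a direct sum of amplifications of twisted algebras of groups $G_1/K$ with $G_1<G$ open, and Theorem \ref{thm.center} applies to these. The computation of the center is thus reduced, for all lcsc groups, to equivariant families of totally disconnected groups. We do not obtain a criterion for totally disconnected groups themselves. For them, and so for the main example of \cite{Vae24}, Theorem \ref{thm.center} is a tautology.

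Several special cases were known. Abelian groups are treated in \cite{BK73}. For connected and simply connected solvable groups, the central decomposition of $L(G)$ is due to Pukanszky \cite{Puk71}, and factoriality of $L(G)$ was characterized by Belti\c{t}\u{a} and Belti\c{t}\u{a} \cite{BB23}. For almost algebraic groups, which are of type I, Duflo described the Plancherel measure by admissible forms \cite{Duf84}. The general Plancherel theory for group extensions in \cite{KL72} requires smooth orbit spaces, and these are not available here. Condition (ii) is close to the factoriality criteria for discrete measured groupoids in \cite{BCDK24}.

The groups $\Gamma_\xi$, the recursion through nilpotent normal subgroups and the representations used in Lemma \ref{lem.reductive} come from Duflo's work \cite{Duf82a,Duf82b}. We add two things: an intrinsic notion of null set that is compatible with this recursion, and a way to run the recursion equivariantly over nonsmooth actions. This is why no algebraicity, solvability, connectedness or type I assumption is needed. Theorem \ref{thm.center} uses the Plancherel theorem for connected reductive groups. Theorem \ref{thm.factor} does not depend on it, see Remark \ref{rem.casimir}.

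\section{Proof of Theorem \ref{thm.center}}

The proof is by induction on the dimension. When $\fe/\ft$ is not semisimple, Lemma \ref{lem.normal} provides a normal subgroup of $E$, which gives rise to a family of smaller groups $E[u]$. Lemma \ref{lem.mackey} expresses the center in terms of this family, and Lemmas \ref{lem.forms} and \ref{lem.null} do the same for the sections in Theorem \ref{thm.center}. The semisimple case is Lemma \ref{lem.reductive}. The action on the parameters $u$ need not be smooth, so the induction in Lemma \ref{lem.fields} is carried out for equivariant fields of groups.

A \emph{$\T$-group} is a lcsc group $E$ such that $E^\circ$ is a Lie group, together with a central embedding of $\T$. Isomorphisms of $\T$-groups are the identity on $\T$, and \emph{natural} means compatible with all such isomorphisms. We write $\lambda_E=\Ind_\T^E\mathrm{id}$ and $M(E)=\lambda_E(E)''$, and we denote the center of $M(E)$ by $\cZ(E)$. The commutant $M(E)'$ is generated by the right translations. We define $X(E)$ as in the introduction, and we denote by $\cO(E)$ the algebra of equivariant sections in Theorem \ref{thm.center}. If $E$ is the extension defined by $\om$, then $M(E)\cong L_\om(G)$. So we have to prove that $\cZ(E)\cong\cO(E)$.

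We use three groups of standard facts. First, suppose that a lcsc group acts on a Borel field of von Neumann algebras over a nonsingular space. By \cite[Proposition B.5]{Zim84}, every fixed element of the direct integral is represented by a Borel section that is equivariant \emph{everywhere}. Suppose moreover that the fibers are of the form $M(H)$ or $M(H)'$, and that the stabilizers implement all inner automorphisms of $H$. Then such a section takes its values in $\cZ(H)$.

Secondly, the maximal tori of a connected Lie group $H$ are conjugate. If $N$ is a closed connected normal subgroup, every torus of $H/N$ is the image of a torus of $H$, see \cite{Iwa49}.

Thirdly, let a $\T$-group $H$ act on a symplectic vector space $W$, with $\T$ acting trivially. Formula \eqref{eq.twist} defines a $\T$-group $H^W$, which has the same Lie algebra as $H$ and the same quotient by $\T$. In particular, $\widetilde E_\xi=E_\xi^{W_\xi}$. The following properties of the metaplectic group can be found in \cite[Part I]{LV80} and \cite[Chapter 4]{Fol89}.
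\begin{enumerate}[label=(M\arabic*)]
\item If $W=W_1\oplus W_2$ is an invariant orthogonal decomposition, then $H^W\cong(H^{W_1})^{W_2}$.
\item If $I\subset W$ is an invariant isotropic subspace, then $H^W\cong H^{I^\perp/I}$.
\item Suppose that $H$ preserves a complex structure for which $\pm$ the symplectic form is the imaginary part of an inner product. The preimage of $\mathrm U(W)$ in $\Mp(W)$ has a character $\delta$ with $\delta(\eps)=-1$ and $\delta^2=\det$. So $(h,m)\mapsto h\,\delta(m)^{-1}$ is an isomorphism $H^W\to H$.
\end{enumerate}
The isomorphisms in (M1) and (M2) induce the identity on $H/\T$ and on the Lie algebra. To see (M2), write the stabilizer of $I$ in $\Sp(W)$ as $U\rtimes(\GL(I)\times\Sp(I^\perp/I))$, with $U$ unipotent. The cover splits over $U$. Over $\GL(I)$, it is the cover on which $\operatorname{sign}\det$ acquires a square root, and this locally constant square root trivializes the associated extension by $\T$. We fix one such isomorphism for each pair $(\dim W,\dim I)$. Since it commutes with conjugation by the stabilizer of $I$, it is natural.

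\begin{lemma}\label{lem.normal}
Let $E$ be a $\T$-group such that $\fe/\ft$ has a nonzero radical. There is a natural closed connected normal subgroup $A\supsetneq\T$ of one of the following two types.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $A$ is abelian.
\item $A$ is a Heisenberg group: $A/\T$ is a vector group and the bracket $\fa/\ft\times\fa/\ft\to\ft$ is nondegenerate.
\end{enumerate}
\end{lemma}
\begin{proof}
The nilradical of $E^\circ/\T$ is a closed nontrivial subgroup. Let $B$ be the preimage in $E$ of the identity component of its center. Then $B$ is closed and connected, $B\neq\T$ and $[\fb,\fb]\subset\ft$. The center $Z(B)$ of the connected nilpotent group $B$ is connected. If $Z(B)\neq\T$, take $A=Z(B)$. Otherwise, $A=B$ is of type (b).
\end{proof}

We keep this $A$ in the next three lemmas. Let $A_c$ be its maximal torus. Then $A_c$ is central in $E^\circ$ and $A/A_c$ is a vector group. Put
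$$Y=\{u\in\fa_1^*\mid iu|_{\fa_c}\text{ is the differential of a character of }A_c\}\;.$$
This is a countable union of affine spaces with tangent space $(\fa/\fa_c)^*$, and each of them is preserved by $E^\circ$. We equip $Y$ with the Lebesgue measure class.

In case (a), we view $Y$ as the set of characters of $A$ that are the identity on $\T$, and we put $E[u]=E_u/\ker u$. In case (b), the group $A$ acts transitively on $Y=\fa_1^*$ with stabilizer $\T$, and we put $E[u]=E_u^{\fa/\ft}$. In both cases, $E[u]$ is a $\T$-group with
$$E[u]/\T=E_u/A_u\qquad\text{and}\qquad\dim E[u]<\dim E\;.$$
Every $g\in E$ induces isomorphisms $E[u]\to E[g\cdot u]$.

\begin{lemma}\label{lem.mackey}
There is a natural isomorphism $\cZ(E)\cong\bigl(\int_Y^\oplus M(E[u])\,du\bigr)^E$.
\end{lemma}
\begin{proof}
(a) Let $\rho$ be the right regular representation on the space of $\lambda_E$. By the Fourier transform on $A$ and induction in stages, $\lambda_E=\int_Y^\oplus\lambda_u\,du$ with $\lambda_u=\Ind_A^Eu$, and the diagonal algebra is $\rho(A)''$. Hence,
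$$\lambda_E(E)'\cap\rho(A)'=\int_Y^\oplus\lambda_u(E)'\,du\;.$$
Write $\lambda_u=\Ind_{E_u}^E\lambda_{E[u]}$. An element $a\in A$ acts by multiplication with the function $xE_u\mapsto(x\cdot u)(a)$. These continuous functions separate the points of $E/E_u$, so that they generate $L^\infty(E/E_u)$. By the imprimitivity theorem, $\lambda_u(E)'$ is isomorphic with $M(E[u])'$ and is generated by the right translations by $E_u$.

For $g\in E$, the unitary $\rho(g)$ carries the fiber over $u$ to the fiber over $g\cdot u$. It conjugates the right translation by $h\in E_u$ into the right translation by $ghg^{-1}$. So $\cZ(E)=\lambda_E(E)'\cap\rho(E)'$ is the algebra of fixed points in $\int_Y^\oplus M(E[u])'\,du$. Fixed points are center valued, and we may therefore replace $M(E[u])'$ by $M(E[u])$.

(b) Fix $u\in Y$. Then $E=E_uA$ and $E_u\cap A=\T$. Let $\sigma$ be the irreducible representation of $A$ on which $\T$ acts by the identity character. Identify $\fa/\ft$ with the kernel of $u$, and let $w$ be the Weil representation of $\Mp(\fa/\ft)$ on the space $H_\sigma$ of $\sigma$. By the Stone--von Neumann theorem, $\lambda_E$ is a multiple of $\Ind_A^E\sigma$. The unitary that sends $f$ to the function $(h,m)\mapsto w(m)f(h)$ transforms $\Ind_A^E\sigma$ into
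$$ha\mapsto\lambda_{E[u]}(h,m)\otimes w(m)\sigma(a)\qquad(h\in E_u,\ a\in A)\;.$$
Thus $M(E)\cong M(E[u])\ovt B(H_\sigma)$, and the resulting isomorphism $\cZ(E)\cong\cZ(E[u])$ is natural in $(E,u)$. Since $E$ is transitive on $Y$, the lemma follows.
\end{proof}

If $\xi\in\fe_1^*$ restricts to $u\in Y$, then $\xi|_{\fe_u}$ defines a linear form $\xi'$ on the Lie algebra $\fe[u]$ of $E[u]$. Let $\Yreg$ be the set of $u\in Y$ at which $\dim\fe\cdot u$ attains its maximum over the connected component of $u$ in $Y$. This set is open, conull and $E$-invariant.

\begin{lemma}\label{lem.forms}
Every admissible form restricts to an element of $Y$. Fix $u\in Y$ and let $\xi$ range over the elements of $\fe_1^*$ with $\xi|_\fa=u$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The map $\xi\mapsto\xi'$ is onto $\fe[u]_1^*$, and its fibers are the $A_u$-orbits. The group $A_\xi$ is connected, and $E_\xi/A_\xi\cong E[u]_{\xi'}/\T$.
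\item $\xi$ is admissible if and only if $\xi'$ is admissible. In that case, $\Gamma_\xi\cong\Gamma_{\xi'}$ naturally.
\item $\xi\in X(E)$ if and only if $\xi'\in X(E[u])$ and all tori of $E_\xi$ act trivially on $T_uY/\fe\cdot u$. The last condition is automatic when $u\in\Yreg$.
\end{enumerate}
\end{lemma}
\begin{proof}
The torus $A_c$ acts trivially on $\fe$. So it embeds into $\widetilde E_\xi^\circ$ for every $\xi$, and the first statement follows.

In case (b), we have $\fe=\fe_u+\fa$ and $\fe_u\cap\fa=\ft$. Hence $\xi\mapsto\xi'$ is bijective, $E_\xi$ is the stabilizer of $\xi'$ in $E_u$, and $W_\xi=W_{\xi'}\oplus\fa/\ft$ is an orthogonal decomposition. This proves (i), and (ii) follows from (M1).

In case (a), we have $\exp(x)\cdot\xi=\xi+x\cdot\xi$ for all $x\in\fa$, because $(\operatorname{ad}x)^2=0$. The image of $x\mapsto x\cdot\xi=-u([x,\cdot\,])$ is the annihilator of $\fe_u$. So $A_\xi=\exp\fa_\xi$, and $A\cdot\xi$ is the set of forms that agree with $\xi$ on $\fe_u$. It follows that the stabilizer of $\xi'$ in $E_u$ is $E_\xi A$, and (i) is proven.

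The image $I$ of $\fa$ in $W_\xi$ is isotropic, and $I^\perp/I=\fe_u/(\fe_\xi+\fa)=W_{\xi'}$. Since $A=\T\times\ker u$, we get from (M2) a natural surjection
$$\widetilde E_\xi\cong E_\xi^{W_{\xi'}}\to E[u]_{\xi'}^{W_{\xi'}}\;.$$
Its kernel is isomorphic with the connected group $A_\xi\cap\ker u$, and its differential pulls back $\xi'$ to $\xi$. This proves (ii).

We prove (iii) in both cases. By complete reducibility, a torus $S\subset E_\xi$ is central in $E_\xi^\circ$ if and only if it acts trivially on $\fe_\xi/\fa_\xi$ and on $\fa_\xi/\fa_c$. By (i), and because tori can be lifted, the first condition holds for all $S$ if and only if all tori of $E[u]_{\xi'}$ are central in its identity component. Since $\fa_\xi$ is the annihilator of $\fe\cdot u$, the space $\fa_\xi/\fa_c$ is dual to $T_uY/\fe\cdot u$. This gives the equivalence.

Finally, take $u\in\Yreg$ and $v\in T_uY$. The rank of $\varphi_t:\fe\to T_uY:x\mapsto x\cdot(u+tv)$ is maximal at $t=0$. So the derivative of $\varphi_t$ at $0$ maps the kernel of $\varphi_0$ into the image of $\varphi_0$. This means that $\fe_u\cdot v\subset\fe\cdot u$. Thus $E_u^\circ$ acts trivially on $T_uY/\fe\cdot u$.
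\end{proof}

\begin{lemma}\label{lem.null}
Let $B\subset X(E)$ be an invariant Borel set and put $B_u=\{\xi'\mid\xi\in B,\ \xi|_\fa=u\}$. Then $B$ is null in $X(E)$ if and only if $B_u$ is null in $X(E[u])$ for a.e.\ $u\in Y$.
\end{lemma}
\begin{proof}
Every $S_\xi$ contains $A_c$. So we only need to consider pairs $(S,\ell)$ such that $S\supset A_c$ and $\ell$ agrees on $\fa_c$ with an element of $Y$. For such a pair, $S\cap A=A_c$, and we define the affine space
$$Y(S,\ell)=\{u\in Y\mid S\text{ fixes }u\text{ and }u|_{\fa_c}=\ell|_{\fa_c}\}\;.$$
For $u\in Y(S,\ell)$, let $\T\subset S'\subset E[u]$ be the torus such that $S'/\T$ is the image of $S$. Let $\ell'$ be the linear form induced by $\ell$ on its Lie algebra. Extending linear forms and averaging over $S$, we see that the affine maps
$$F(S,\ell)\to Y(S,\ell):\xi\mapsto\xi|_\fa\qquad\text{and}\qquad\{\xi\in F(S,\ell)\mid\xi|_\fa=u\}\to F(S',\ell'):\xi\mapsto\xi'$$
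are surjective. For $\xi\in X(E)$, Lemma \ref{lem.forms} gives $S_{\xi'}/\T\cong S_\xi/A_c$. So if $\xi\in X(E)$ lies in the domain of the second map, then $S_\xi=S$ if and only if $S_{\xi'}=S'$.

Let $N(S,\ell)$ be the set of $u\in Y(S,\ell)$ for which $\{\eta\in B_u\cap F(S',\ell')\mid S_\eta=S'\}$ has positive measure in $F(S',\ell')$. Since $B$ is $A_u$-invariant, a form $\xi$ over $u$ belongs to $B$ if and only if $\xi'\in B_u$. By the Fubini theorem, $B$ is null if and only if every $N(S,\ell)$ is null in $Y(S,\ell)$.

On the other hand, tori of $E_u/A_u$ lift to tori of $E_u$. So every pair that occurs in the definition of null sets for $E[u]$ is of the form $(S',\ell')$. The set of $u$ for which $B_u$ is not null is therefore the union of all the $N(S,\ell)$. If $N(S,\ell)\neq\emptyset$, admissibility implies that $2i\ell$ is the differential of a character of $S$. Hence only countably many $E^\circ$-conjugacy classes of pairs contribute. Also, $g\cdot N(S,\ell)=N(g\cdot(S,\ell))$. It remains to prove the following statement.
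\begin{equation}\label{eq.null}
N(S,\ell)\text{ is null in }Y(S,\ell)\quad\Longleftrightarrow\quad E^\circ\cdot N(S,\ell)\text{ is null in }Y\;.
\end{equation}

The tangent space of $Y(S,\ell)$ is $(T_uY)^S$. So $S$ acts trivially on $T_uY/\fe\cdot u$ if and only if $Y(S,\ell)$ is transverse to the orbit $E^\circ\cdot u$ at $u$. Let $U\subset Y(S,\ell)$ be the open set where this holds. By Lemma \ref{lem.forms}(iii), $N(S,\ell)\subset U$. The action map $E^\circ\times U\to Y$ is a submersion, so that preimages of null sets are null. This proves the implication $\Leftarrow$ in \eqref{eq.null}.

Conversely, assume that $N(S,\ell)$ is null. The complement of $\Yreg$ is invariant and null, and may be ignored. On each component of $Y$, the $E^\circ$-orbits in $\Yreg$ form a smooth foliation $\mathcal F$, and $U\cap\Yreg$ is transverse to $\mathcal F$. The induced foliation $\mathcal F_U$ of $U\cap\Yreg$ has tangent spaces $(\fe\cdot u)^S=\fe^S\cdot u$. Its leaves are thus the orbits of the connected centralizer of $S$, and $N(S,\ell)\cap\Yreg$ is a union of leaves.

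Choose countably many transversals $\Sigma_j$ for $\mathcal F_U$ that together meet all its leaves. Each $N(S,\ell)\cap\Sigma_j$ is null in $\Sigma_j$. The $\Sigma_j$ are also transversals for $\mathcal F$, and the saturation of a null subset of a transversal is null. So $E^\circ\cdot N(S,\ell)$ is null in $Y$.
\end{proof}

We next treat the groups to which Lemma \ref{lem.normal} does not apply.

\begin{lemma}\label{lem.reductive}
If $\fe/\ft$ is semisimple or zero, there is a natural isomorphism $\cZ(E)\cong\cO(E)$.
\end{lemma}
\begin{proof}
If $\fe=\ft$, then $X(E)$ is a point $\xi$ with $\Gamma_\xi=E$, and there is nothing to prove. In general, $\fe=\ft\oplus[\fe,\fe]$. The automorphism group of $[\fe,\fe]$ has finitely many components, so that $(\ker\Ad)\,E^\circ$ is an open subgroup of finite index in $E$.

\smallskip\noindent\emph{Step 1. Generic forms and null sets.}
Call $\xi\in\fe_1^*$ \emph{generic} if $\fc=\fe_\xi$ is a Cartan subalgebra and the restriction of $\xi$ to the split part $\fc_s$ of $\fc$ is not orthogonal to any root of $\fc_s$ in $\fe$. Given such a $\xi$, let $\fl$ be the centralizer of $\fc_s$. Let $\fn$ be the sum of the root spaces of $\fc_s$ whose roots have a positive inner product with $\xi|_{\fc_s}$. Let $P$ be the normalizer in $E$ of the parabolic subalgebra $\fl+\fn$, and put
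$$P_1=P\cap E^\circ\;,\qquad Q=P^\circ\;,\qquad C=E_\xi^\circ\;.$$
Then $E_\xi\subset P$, and $E_\xi Q$ is open and of finite index in $P$, because it contains $(\ker\Ad)\,Q$. Also $E_\xi\cap Q=C$, since a Cartan subgroup of a connected reductive group is connected when it is compact modulo the center.

The roots of $\fc$ in $\fl$ are imaginary, and $i\xi$ determines a positive system. Write $\rho_c$ and $\rho_n$ for the half sums of the positive compact and noncompact roots. The sum of the root spaces of the positive noncompact and the negative compact roots defines an $E_\xi$-invariant complex structure on $\fl/\fc$ as in (M3). The corresponding character $\delta$ has differential $\rho_n-\rho_c$. By (M2) with $I=\fn$, followed by (M3), the form $\xi$ is admissible if and only if $i\xi+\rho_n-\rho_c$ is the differential of a character $\psi$ of $C$. In that case, there is a natural isomorphism
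\begin{equation}\label{eq.Gamma}
\Gamma_\xi\cong E_\xi/\ker\psi\;.
\end{equation}
So the admissible generic elements of $\fc^*=(\fe^*)^\fc$ form the generic part of a countable union of affine spaces $\{\xi\in\fc^*\mid\xi|_\fs=\ell\}$, where $S$ is the maximal torus of $C$. We equip these spaces with Lebesgue measure.

We claim that the generic elements are conull in $X(E)$, and that an invariant Borel set of generic elements is null if and only if it meets every $\fc^*$ in a set of measure zero. Fix a pair $(S,\ell)$. The centralizer $\fm$ of $S$ in $\fe$ is reductive, $\fs$ is central in $\fm$, and $F(S,\ell)=\{\xi\in\fm^*\mid\xi|_\fs=\ell\}$. Almost every element of $F(S,\ell)$ is therefore regular semisimple for $\fm$. If such an element lies in $X(E)$ and has $S_\xi=S$, then $\fe_\xi=\fm_\xi$ is a Cartan subalgebra of $\fm$, and hence of $\fe$. The claim now follows from Weyl's integration formula for $\fm$, since the condition on $\xi|_{\fc_s}$ only removes finitely many hyperplanes.

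\smallskip\noindent\emph{Step 2. The Plancherel theorem for $E^\circ$.}
We recall the results that we need. They are due to Harish-Chandra \cite{HC76} for groups with finite center, and to Wolf and Herb \cite{Wol74,HW86} in general. See \cite[Chapter III]{Duf82a} and \cite{DV88} for the formulation with linear forms, and \cite[Theorem 9.20]{Kna86} for the lowest $K$-type. Connected reductive groups and their Levi subgroups are of type I. Below, all forms are generic and admissible.
\begin{enumerate}[label=(H\arabic*)]
\item The group $Q/\exp\fn$ has a relative discrete series representation $\sigma_\xi$ with Harish-Chandra parameter $i\xi$. If $\eta$ defines the same parabolic subalgebra as $\xi$, then $\sigma_\eta\cong\sigma_\xi$ if and only if $\eta\in Q\cdot\xi$. Let $K$ be the connected subgroup defined by $\fc$ and the compact roots. The $K$-type with highest weight $\psi$ occurs in $\sigma_\xi$ exactly once.
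\item If $\pi$ is an irreducible representation of $P_1$ whose restriction to $Q$ contains $\sigma_\xi$, then $\Ind_{P_1}^{E^\circ}\pi$ is irreducible. Two representations obtained in this way are equivalent if and only if the pairs $(P_1,\pi)$ are conjugate under $E^\circ$.
\item $\lambda_{E^\circ}$ is quasi-equivalent with $\bigoplus_\fc\int^\oplus\Ind_Q^{E^\circ}\sigma_\xi\,d\xi$. Here $\fc$ runs through representatives of the conjugacy classes of Cartan subalgebras, and $d\xi$ is the measure on $\fc^*$ from Step 1.
\end{enumerate}

\smallskip\noindent\emph{Step 3. The commutant of $\Pi_\xi=\Ind_Q^E\sigma_\xi$ is naturally isomorphic with $M(\Gamma_\xi)'$.}
Let $v$ be a highest weight vector of the $K$-type in (H1). Conjugation by $h\in E_\xi$ preserves $Q$, $K$, the positive roots and the class of $\sigma_\xi$. So there is a unique unitary $V(h)$ such that
$$V(h)\sigma_\xi(q)v=\sigma_\xi(hqh^{-1})v\qquad\text{for all }q\in Q\;.$$
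Then $V$ is a continuous representation of $E_\xi$, and $\sigma_\xi(c)=\psi(c)V(c)$ for $c\in C$. Using \eqref{eq.Gamma}, the unitary that sends $f$ to the function $h\mapsto V(h)f(h)$ transforms $\Ind_Q^{E_\xi Q}\sigma_\xi$ into
$$hq\mapsto\lambda_{\Gamma_\xi}(h)\otimes V(h)\sigma_\xi(q)\;.$$
Since $\sigma_\xi$ is irreducible, the commutant of this representation is $M(\Gamma_\xi)'\otimes1$. By (H1), the stabilizer in $P$ of the class of $\sigma_\xi$ is $E_\xi Q$. So the commutant does not change when we induce further to $\varrho=\Ind_Q^P\sigma_\xi$.

It remains to induce from $P$ to $E$. We have
$$\Pi_\xi|_{E^\circ}=\bigoplus_{g\in E/PE^\circ}g\cdot\Ind_{P_1}^{E^\circ}(\varrho|_{P_1})\;.$$
The representation $\varrho|_{P_1}$ is a direct integral of representations $\pi$ as in (H2), attached to $P$-conjugates of $\xi$. For distinct cosets $gPE^\circ$, the parabolic subgroups $gP_1g^{-1}$ are not conjugate under $E^\circ$. By (H2), the summands are thus disjoint.

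The group $P_1$ is its own normalizer in $E^\circ$. So, again by (H2), the map $\pi\mapsto\Ind_{P_1}^{E^\circ}\pi$ sends inequivalent irreducibles to inequivalent irreducibles. As the groups involved are of type I, every operator commuting with $\Ind_{P_1}^{E^\circ}(\varrho|_{P_1})$ is induced from an operator commuting with $\varrho(P_1)$.

We conclude that $\Pi_\xi(E)'$ commutes with $L^\infty(E/P)$. By the imprimitivity theorem, $\Pi_\xi(E)'\cong\varrho(P)'\cong M(\Gamma_\xi)'$.

\smallskip\noindent\emph{Step 4. Conclusion.}
A generic $E$-orbit meets the finitely many spaces $\fc^*$ of (H3) in a finite set. Choose a Borel subset $\Xi$ of their union that meets every generic admissible orbit exactly once. Inducing (H3) to $E$, we get that $\lambda_E$ is quasi-equivalent with $\Pi=\int_\Xi^\oplus\Pi_\xi\,d\xi$.

By (H1) and (H2), each irreducible representation in the decomposition of $\Pi_\xi|_{E^\circ}$ determines the orbit $E\cdot\xi$. Since $E^\circ$ is of type I, the diagonal algebra $L^\infty(\Xi)$ is contained in $\Pi(E^\circ)''$. Therefore,
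$$M(E)\cong\int_\Xi^\oplus\Pi_\xi(E)''\,d\xi\qquad\text{and, by Step 3,}\qquad\cZ(E)\cong\int_\Xi^\oplus\cZ(\Gamma_\xi)\,d\xi\;.$$
The group $E_\xi$ acts on $\Gamma_\xi$ by inner automorphisms. So a center valued section on $\Xi$ extends uniquely to an equivariant section on $E\cdot\Xi$. By Step 1, the last integral thus equals $\cO(E)$.

Equip $X(E)$ with the image of Haar measure times $d\xi$ under $(g,\xi)\mapsto g\cdot\xi$. This measure class is natural, and its invariant null sets are the null sets of the introduction. Our isomorphism sends $z$ to its disintegration in $\int_{X(E)}^\oplus\Pi_\xi$, and is therefore natural.
\end{proof}

We now need the previous constructions for families of groups. By a \emph{Borel field of $\T$-groups} over a standard Borel space $\Omega$, we mean a family $E_y=H_y/K_y$ of subquotients of one fixed $\T$-group $L$. We require that $y\mapsto H_y$ and $y\mapsto K_y$ are Borel maps into the Chabauty space of $L$, and that each $K_y$ has finitely many components. The disjoint union of the $E_y$ is then a standard Borel space. Choosing Haar measures in a Borel way, $M(E_y)$ becomes a Borel field of von Neumann algebras.

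Our constructions preserve Borel fields, for the following reasons.
\begin{itemize}
\item The Lie algebra of $H_y$ is $\{x\mid\exp(tx)\in H_y\text{ for all }t\in\Q\}$, and $\fa_y$ is obtained from $\fe_y$ by linear algebra. Stabilizers depend in a Borel way on the point.
\item A form $\xi$ is admissible if and only if $\xi(x)\in2\pi\Z$ for every $x\in\fe_\xi$ whose exponential in $\widetilde E_\xi$ is trivial. All tori of $E_\xi$ are central in $E_\xi^\circ$ if and only if the set $\{x\in\fe_\xi\mid\exp x=1\}$ is central in $\fe_\xi$. In that case, this set spans the Lie algebra of $S_\xi$. These conditions, and the one defining $Y$, are Borel by the theorem on projections of Borel sets with $\sigma$-compact sections \cite[Theorem 18.18]{Kec95}.
\item After a Borel choice of symplectic bases, the groups $E_y[u]$ and $\Gamma_{y,\xi}$ form Borel fields of subquotients of the product of $L$ and finitely many metaplectic groups. This also gives the Borel structure used in Theorems \ref{thm.center} and \ref{thm.factor}.
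\item The isomorphisms in Lemmas \ref{lem.mackey} and \ref{lem.reductive} come from the disintegration of explicit induced representations, and these form Borel fields. In Lemma \ref{lem.reductive}, there are only countably many possibilities for $\fe_y$. For each of them, the $\sigma_\xi$ are obtained from one Borel family of representations of the corresponding subgroups of the simply connected group.
\end{itemize}

Fix a lcsc group $G$. A \emph{$G$-field} $\cE$ consists of a nonsingular standard $G$-space $\Omega$, a Borel field of $\T$-groups $(E_y)_{y\in\Omega}$, and a Borel action of $G$ by isomorphisms $E_y\to E_{g\cdot y}$. We require that every inner automorphism of $E_y$ is implemented by an element of $G_y$. Put
$$\cZ(\cE)=\Bigl(\int_\Omega^\oplus M(E_y)\,dy\Bigr)^G\;.$$
Define $\cO(\cE)$ as the algebra of bounded $G$-equivariant Borel sections $z_{y,\xi}\in M(\Gamma_{y,\xi})$, for $y\in\Omega$ and $\xi\in X(E_y)$. We identify such a section with $0$ if $\{\xi\mid z_{y,\xi}\neq0\}$ is null in $X(E_y)$ for a.e.\ $y$.

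\begin{lemma}\label{lem.fields}
For every $G$-field $\cE$, there is a natural isomorphism $\cZ(\cE)\cong\cO(\cE)$.
\end{lemma}
\begin{proof}
We use induction on $\max_y\dim E_y$. Both algebras decompose along invariant Borel partitions of $\Omega$. So we may assume that $\fe_y/\ft$ has a nonzero radical either for all $y$ or for none.

We make the following observation. Let $N_y$ be a Borel field of direct integrals, such as $\int^\oplus M(E_y[u])\,du$, on which $G$ and the groups $E_y$ act in the natural way. Then
\begin{equation}\label{eq.stages}
\Bigl(\int_\Omega^\oplus N_y^{E_y}\,dy\Bigr)^G=\Bigl(\int_\Omega^\oplus N_y\,dy\Bigr)^G\;.
\end{equation}
Indeed, an element on the right has an everywhere equivariant representative. Its value at $y$ is fixed by $G_y$, and hence by $E_y$. In the same way, $\cZ(\cE)=(\int_\Omega^\oplus\cZ(E_y)\,dy)^G$.

If all radicals are zero, apply Lemma \ref{lem.reductive} in each fiber, and then \eqref{eq.stages} with $N_y=\int_{X(E_y)}^\oplus M(\Gamma_{y,\xi})$. We obtain $\cZ(\cE)\cong\cO(\cE)$.

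If all radicals are nonzero, let $Y_y$ be the parameter space attached to $E_y$. Define
$$\Omega'=\{(y,u)\mid y\in\Omega,\ u\in Y_y\}\qquad\text{and}\qquad E'_{(y,u)}=E_y[u]\;,$$
and equip $\Omega'$ with the integral of the Lebesgue measure classes. By naturality, $G$ acts on these data. The action is nonsingular, because it is affine on the components of the fibers. An inner automorphism of $E_y[u]$ is induced by an inner automorphism of $E_y$ that fixes $u$, and thus by an element of $G_{(y,u)}$. We have therefore defined a $G$-field $\cE'$, whose maximal dimension is smaller. Lemma \ref{lem.mackey} and \eqref{eq.stages} give $\cZ(\cE)\cong\cZ(\cE')$.

We finally compare $\cO(\cE)$ and $\cO(\cE')$. By Lemma \ref{lem.null}, we may discard on both sides everything that lies over the complements of the sets $(Y_y)_{\mathrm{reg}}$. Over the remaining $u$, Lemma \ref{lem.forms} identifies $X(E_y[u])$ with the set of $(A_y)_u$-orbits in $\{\xi\in X(E_y)\mid\xi|_{\fa_y}=u\}$, and it identifies $\Gamma_{y,\xi}$ with $\Gamma_{(y,u),\xi'}$. The group $(A_y)_u$ acts trivially on $E_y[u]$. So equivariant sections for $\cE$ and for $\cE'$ correspond bijectively. Borel sections correspond to Borel sections, since $\xi\mapsto\xi'$ has a Borel right inverse.

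Let $B$ be the set where such a section is nonzero. The set of $(y,u)$ for which $B_{y,u}$ is not null is defined by the existence of a pair $(\fs,\ell)$ satisfying a Borel condition. It is thus analytic, and hence measurable. By Lemma \ref{lem.null} and the Fubini theorem, the section vanishes in $\cO(\cE)$ if and only if it vanishes in $\cO(\cE')$. So $\cO(\cE)\cong\cO(\cE')$, and the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.center}]
Apply Lemma \ref{lem.fields} to the $G$-field that consists of the single group $E$, on which $G=E/\T$ acts by conjugation.
\end{proof}

\section{Proof of Theorem \ref{thm.factor}}

\begin{proof}[Proof of Theorem \ref{thm.factor}]
By Theorem \ref{thm.center}, we have to determine when $\cO(E)=\C1$. The sections with $z_\xi\in\C1$ for all $\xi$ are the invariant functions on $X$. They are all constant outside a null set if and only if (i) holds. So it suffices to prove that (ii) holds if and only if every equivariant section is scalar valued outside a null set.

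Since $\pi_0(G_\xi)$ is discrete, $M(\Gamma_\xi)$ has a canonical tracial state $\tau$. It satisfies $\tau(\lambda_{\Gamma_\xi}(t))=t$ for $t\in\T$, and $\tau(\lambda_{\Gamma_\xi}(\gamma))=0$ for $\gamma\notin\T$.

Let $(C_\xi)$ be a family as in (ii). Put $z_\xi=0$ if $C_\xi$ is empty, and otherwise
$$z_\xi=\frac1{|C_\xi|}\sum_{\gamma\in C_\xi}\lambda_{\Gamma_\xi}(\gamma)\;.$$
This is a bounded equivariant Borel section. The terms of the sum are orthogonal to each other and to $1$. So $z_\xi\notin\C1$ whenever $C_\xi\neq\emptyset$.

Conversely, let $z$ be an equivariant section such that $\{\xi\mid z_\xi\notin\C1\}$ is not null. Define $f_\xi(\gamma)=\tau(z_\xi\lambda_{\Gamma_\xi}(\gamma)^*)$. Then $f_\xi(t\gamma)=\overline t\,f_\xi(\gamma)$ for all $t\in\T$, and $|f_\xi|$ is square summable on $\pi_0(G_\xi)$. For $n\geq1$, put
$$C^n_\xi=\{\gamma\in\Gamma_\xi\setminus\T\mid f_\xi(\gamma)\in[1/n,+\infty)\}\;.$$
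These sets form an equivariant Borel family. They meet each coset of $\T$ at most once, and they are finite. If $z_\xi\notin\C1$, then $C_\xi^n\neq\emptyset$ for some $n$. So there is an $n$ for which $\{\xi\mid C_\xi^n\neq\emptyset\}$ is not null, and (ii) fails.
\end{proof}

\begin{remark}\label{rem.casimir}
The results (H1)--(H3) can be avoided in the proof of Theorem \ref{thm.factor}. Apply the reduction in the proof of Lemma \ref{lem.fields} until all $\fe_y/\ft$ are semisimple or zero, and call the resulting field $\cE$. If $\fe_y=\ft$ for a.e.\ $y$, then $\cZ(\cE)=\cO(\cE)$ by definition.

Otherwise, both algebras are nontrivial. When $\fe_y\neq\ft$, the Casimir element of $[\fe_y,\fe_y]$ acts in $\lambda_{E_y}$ as an essentially self-adjoint differential operator of order two \cite{NS59}. Its Cayley transform is a natural nonscalar element of $\cZ(E_y)$. The Killing form gives a natural function on $X(E_y)$. It is not essentially constant, since the affine spaces in Step 1 of Lemma \ref{lem.reductive} are together Zariski dense in $\fc^*\cap(\fe_y)_1^*$. So in all cases, $\cZ(E)=\C1$ if and only if $\cO(E)=\C1$.
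\end{remark}

\end{document}
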